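# The mixed chain rule in orthogonal calculus and the derivatives of embedding spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the chain rule for the composite of a functor on Euclidean spaces with a finitary homotopy functor. It was conjectured by Arone and Ching for spectra, and by Malin and Taggart for spaces and in a form that includes module structures. In particular, the Weiss derivatives of a reduced space-valued functor form a spectral Lie algebra, Koszul dual to the derivatives of its suspension spectrum. We then compute, integrally, all Weiss derivatives of the space of embeddings modulo immersions of a compact manifold in Euclidean space. They are dual to moduli spaces of connected graphs.

## 1. Introduction

Let $\mathcal J$ be the ∞-category of finite-dimensional real inner product spaces and isometric embeddings. Orthogonal calculus [W1] assigns to a functor $F$ from $\mathcal J$ to pointed spaces $\mathcal S_*$ or to spectra $\mathrm{Sp}$ its derivatives $\Theta_nF\in \mathrm{Sp}^{BO(n)}$. They form an object of the category of orthogonal sequences
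$$\mathrm{OSeq}=\mathrm{Fun}(\mathcal J^{\simeq},\mathrm{Sp}),$$
which is symmetric monoidal under Day convolution. Call $F$ *reduced* if $\operatorname{colim}_kF(\mathbb R^k)\simeq *$.

We write $\partial_*$ for Goodwillie derivatives and put $\mathcal O_{\mathcal C}=\partial_*\mathrm{id}_{\mathcal C}$. Thus $\mathcal O_{\mathrm{Sp}}$ is the trivial operad $\mathbf 1$, and $\mathcal O_{\mathcal S_*}$ is the spectral Lie operad $\mathbb L$. A symmetric sequence $P$ acts by $P\circ X=\bigoplus_k(P(k)\otimes X^{\otimes k})_{h\Sigma_k}$.

### Previous results

Arone and Ching [AC] proved the chain rule in Goodwillie calculus. As recorded in [MT], they conjectured the *mixed chain rule*
$$\Theta(GF)\simeq\partial_*G\circ\Theta F$$
for reduced $F:\mathcal J\to\mathrm{Sp}$ and $G:\mathrm{Sp}\to\mathrm{Sp}$. Barnes and Eldred [BE] treated composites with the particular functor $V\mapsto S^V$. Hahn and Yuan [HY] made the stable Weiss tower multiplicative.

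Malin and Taggart [MT] lifted the derivatives of spectrum-valued functors to the category $\mathcal W$ of right modules over the Koszul dual $K(\mathrm{OEpi})$ of $\mathrm{OEpi}=\mathcal J^{op}$. The first four conjectures of their introduction are:

1. The trivial-module functor $\mathrm{Triv}:\mathrm{OSeq}\to\mathrm{RMod}_{\mathrm{OEpi}}$ is symmetric monoidal. This would give $\mathcal W$ a tensor product for which Koszul duality is symmetric monoidal.
2. The product rule holds in $\mathcal W$.
3. The Arone–Ching chain rule holds in $\mathcal W$.
4. The derivatives of a space-valued functor form an $(\mathbb L,K(\mathrm{OEpi}))$-bimodule, that is, an $\mathbb L$-algebra in $\mathcal W$. For reduced $F$ and $G:\mathcal S_*\to\mathcal S_*$, one has $\Theta(GF)\simeq\partial_*G\circ_{\mathbb L}\Theta F$ as bimodules.

Their intended application is to $\overline{\mathrm{Emb}}=\mathrm{hofib}(\mathrm{Emb}\to\mathrm{Imm})$. Arone [A] computed the derivatives of $\Sigma^\infty\overline{\mathrm{Emb}}(M,N\times V)$ for tame $M$ and tame, stably parallelizable $N$. He announced a description of the unstable derivatives by spaces of connected graphs. To my knowledge no proof has appeared. Graph descriptions of the *rational* homotopy of these spaces are known [AT, FTW].

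### New results

**Theorem A.** *The category $\mathcal W$ has a presentably symmetric monoidal structure for which the following functors are symmetric monoidal: Koszul duality on levelwise finite modules, the forgetful functor $u:\mathcal W\to\mathrm{OSeq}$, and*
$$\Theta:(\mathrm{Fun}(\mathcal J,\mathrm{Sp}),\otimes_{\rm pointwise})\to\mathcal W.$$
*However, $\mathrm{Triv}$ is not monoidal for the Day convolutions defined by direct sum.*

So conjecture 1 is false, but a tensor product with the properties it was meant to supply exists. We prove conjectures 2–4 for this product, with $F$ reduced and $G$ reduced and finitary in 3 and 4. Finitary means preserving filtered colimits.

**Theorem B.** *Let $\mathcal V$ be $\mathcal W$ or $\mathrm{OSeq}$.*

1. *For reduced $F:\mathcal J\to\mathcal S_*$, the derivatives of $F$ naturally underlie an $\mathbb L$-algebra $\mathfrak L(F)$ in $\mathcal V$. It is the unique $\mathbb L$-algebra of positive weight whose Chevalley–Eilenberg coalgebra is $\Theta\Sigma^\infty F$.*
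2. *Put $\mathfrak L(F)=\Theta F$ for spectrum-valued $F$. Let $\mathcal C,\mathcal D\in\{\mathcal S_*,\mathrm{Sp}\}$, let $F:\mathcal J\to\mathcal C$ be reduced, and let $G:\mathcal C\to\mathcal D$ be reduced and finitary. There is a natural equivalence of $\mathcal O_{\mathcal D}$-algebras in $\mathcal V$*
$$\mathfrak L(GF)\simeq\partial_*G\circ_{\mathcal O_{\mathcal C}}\mathfrak L(F).$$

No connectivity or analyticity is assumed.

In §6.1 we define a pointed $O(n)$-space $\mathcal H_n(M)$. It is a compactified moduli space of connected metric graphs with legs marked by points of $M$, together with an orthonormal framing $\mathbb R^n\cong H_1(\text{graph},\text{marked ends};\mathbb R)$.

**Theorem C.** *Let $M\subset\mathbb R^d$ be a compact smooth submanifold, with $d\geq2$. For every $n\ge1$ there is an equivalence of spectra with $O(n)$-action*
$$\Theta_n\big(V\mapsto\overline{\mathrm{Emb}}(M,\mathbb R^d\oplus V)\big)\simeq \mathrm{map}\big(\Sigma^\infty\mathcal H_n(M),\ S^{\mathrm{Ad}_n\oplus(\mathbb R^n\otimes\mathbb R^d)}\big),$$
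*where $\mathrm{Ad}_n$ is the adjoint representation. In particular, these derivatives depend only on $d$ and the homotopy type of $M$.*

This is a description of the kind Arone announced, for Euclidean targets. We do not treat other targets.

### Method

The key input is the idea of Blans and Blom [BB2] of differentiating the tensor product. It makes $\partial_*$ a symmetric monoidal functor to right modules, compatibly with the chain rule. An algebra $X$ therefore defines a monoidal functor $H\mapsto\partial_*H\circ_{\mathcal O}X$.

We show that every convergent monoidal functor to $\mathcal V$ has this form for a unique $X$ (Theorem 4.2). We apply this to $H\mapsto\Theta(HF)$, and the chain rule follows from uniqueness.

## 2. Recollections

Categories are ∞-categories, and $\mathrm{map}$ denotes a mapping spectrum. A *tensor functor* is a colimit-preserving symmetric monoidal functor, and $\mathrm{Tens}(-,-)$ is the category of these. A *coalgebra* is a nonunital cocommutative coalgebra, with no divided powers or conilpotence imposed.

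Let $\mathcal E=\mathrm{Fun}(\mathcal J,\mathrm{Sp})$ with the pointwise tensor product. Put
$$h_U=\Sigma^\infty_+\mathcal J(U,-),\qquad \chi_A(V)=\Sigma^\infty S^{A\otimes V},\qquad y_A=\Sigma^\infty_+\mathcal J^\simeq(A,-)\in\mathrm{OSeq}.$$
A subscript $n$ stands for $\mathbb R^n$. There is a cofibre sequence $h_1\to h_0=\chi_0\to\chi_1$.

We use the following facts from [W1], its erratum, and [BO].

**(O1)** For space- or spectrum-valued functors, $T_n$ is a left exact localization onto the $n$-polynomial functors. These are the $F$ with $F(V)\simeq\lim_{0\ne U\subset\mathbb R^{n+1}}F(V\oplus U)$, and they are also $(n+1)$-polynomial. Moreover $T_0F=\operatorname{colim}_kF(\mathbb R^k)$.

**(O2)** For $F\in\mathcal E$, the fibre of the map in (O1) is a shift of $\mathrm{map}(h_V\otimes\chi_{n+1},F)$. Hence $\ker T_n$ is the localizing subcategory generated by the $h_V\otimes\chi_{n+1}$, and it is a tensor ideal.

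**(O3)** The functor $X\mapsto(X\otimes\chi_n)_{hO(n)}$ identifies $\mathrm{Sp}^{BO(n)}$ with the $n$-homogeneous objects of $\mathcal E$. For $n\geq1$, the functor $\Omega^\infty$ identifies these with the $n$-homogeneous space-valued functors. The layer $D_nF=\mathrm{fib}(T_nF\to T_{n-1}F)$ corresponds to $\Theta_nF$. In particular, $\Theta_n$ preserves finite limits.

**(O4)** A map that is $((n+1)\dim V-c)$-connected at each $V$, for a constant $c$, is a $T_n$-equivalence.

Since $\Omega^\infty$ preserves polynomial functors, $\Sigma^\infty$ preserves $T_n$-equivalences.

For $\mathcal C\in\{\mathcal S_*,\mathrm{Sp}\}$, let $\mathcal F_{\mathcal C}=\mathrm{Fun}(\mathcal C^{\rm fin},\mathrm{Sp})$ be the category of finitary functors $\mathcal C\to\mathrm{Sp}$, with the pointwise tensor product. We use two theorems of Blans and Blom.

**(G1)** On reduced finitary functors, $\partial_*$ is a 2-functor to the Morita 2-category. Thus $\partial_*G$ is an $(\mathcal O_{\mathcal D},\mathcal O_{\mathcal C})$-bimodule, and $\partial_*(HG)\simeq\partial_*H\circ_{\mathcal O_{\mathcal D}}\partial_*G$. On mapping categories, $\partial_*$ preserves colimits and finite limits. See [BB1, Theorem 4.4.7] and [BB2, §3.1].

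**(G2)** The functor $\partial_*:\mathcal F_{\mathcal C}\to(\mathrm{RMod}_{\mathcal O_{\mathcal C}},\circledast)$ is a tensor functor to Day convolution. The equivalence in (G1) is symmetric monoidal in $H\in\mathcal F_{\mathcal D}$. See [BB2, §4]: the naturality is proved for reduced $H$ in §4.1, and passes to all $H$ by the unitalization of §4.5.

The composition product is the reverse of composition of tensor endofunctors of $(\mathrm{SSeq},\circledast)$, and this induces $\circledast$ on right modules [BB2, §§2.5, 4.3]. So the bar construction defining $N\circ_{\mathcal O}X$ is a simplicial object in tensor functors of $N$.

Consequently an $\mathcal O_{\mathcal C}$-algebra $X$ in a stable presentably symmetric monoidal category gives a tensor functor
$$\Phi_X(H)=\partial_*H\circ_{\mathcal O_{\mathcal C}}X .$$
By (G2), there is a natural equivalence of tensor functors
$$\Phi_X(-\circ G)\simeq\Phi_{\partial_*G\circ_{\mathcal O_{\mathcal C}}X}.\tag{2.1}$$

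## 3. The product rule

Call a functor on $\mathcal J$ or $\mathcal J^\simeq$ *levelwise finite* if its values are finite spectra. For $X\in\mathrm{OSeq}$, put $(\mathbb DX)(A)=\mathrm{map}(X,y_A)$.

**Lemma 3.1.** *We have $(\mathbb DX)_n\simeq\mathrm{map}(X_n,S^{\mathrm{Ad}_n})$. The functor $\mathbb D$ is a symmetric monoidal anti-equivalence of levelwise finite sequences, with $\mathbb D\mathbb D\simeq\mathrm{id}$.*

*Proof.* For a compact Lie group $G$, Atiyah duality gives $\mathbb S[G]\simeq\mathrm{map}(\mathbb S[G],S^{\mathrm{Ad}})$. This proves the formula, so $\mathbb D$ is an anti-equivalence. It is adjoint to itself, hence its own inverse.

It is lax symmetric monoidal by the universal property of Day convolution. Take $X,Y$ in weights $a,b$, and put $H=O(a)\times O(b)\subset G=O(a+b)$. The structure map is the composite
$$\mathrm{Ind}_H^G\big((\mathbb DX)_a\otimes(\mathbb DY)_b\big)\to\mathrm{Ind}_H^G\,\mathrm{map}_H(X_a\otimes Y_b,\mathbb S[H])\to\mathrm{map}_H(X_a\otimes Y_b,\mathbb S[G]).$$
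The first map is an equivalence because $X_a$ and $Y_b$ are finite and group rings are shifts of coinduced modules. The second is an equivalence because $G$ is a finite free $H$-complex. ∎

Part (b) of the next lemma is known [BKT]. We include a short proof.

**Lemma 3.2.** *(a) The compact objects of $\mathcal E$ are closed under $\otimes$ and include all $\chi_A$.*

*(b) The natural map $\Sigma^\infty_+\mathcal J(A,B)\to\mathrm{map}(\chi_A,\chi_B)$ is an equivalence.*

*Proof.* The functor $s_U(V)=U\oplus V$ is equivalent to the left fibration $\mathcal J_{U/}\to\mathcal J$. Hence $h_U\otimes F\simeq s_{U!}s_U^*F$.

(a) Left Kan extension preserves compact objects, so it suffices to show that $s_1^*h_B$ is compact. Write $f\in\mathcal J(B,\mathbb R\oplus V)$ as $(\lambda,g)$, with $\lambda\in B^*$. The open sets $\{|\lambda|<1\}$ and $\{\lambda\neq0\}$ cover this space. They and their intersection are naturally equivalent, respectively, to
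$$\mathcal J(B,V),\qquad \operatorname{colim}_{b\in S(B)}\mathcal J(b^\perp,V),\qquad S(B)\times\mathcal J(B,V).$$
The first and third descriptions come from the polar decomposition of $g$. For the second, put $b=\lambda/|\lambda|$. Then $f(b^\perp)\subset V$, and $f(b)$ ranges over an open hemisphere. All three functors have compact suspension spectra. Finally, $\chi_1$ is compact and $\chi_n=\chi_1^{\otimes n}$.

(b) The case $A=0$ is the Yoneda lemma. For $A=\mathbb R$ we have, naturally in $B$,
$$\mathrm{map}(\chi_1,\chi_B)\simeq\mathrm{fib}(\mathbb S\to\Sigma^\infty S^B)\simeq h_1(B).$$
So our map is an endomorphism of $h_1$. It is invertible at $B=\mathbb R$ by (O3), and hence everywhere by Yoneda.

Next consider the map $\operatorname{colim}_{b\in S(B)}\chi_{b^\perp}\to\underline{\mathrm{Hom}}(\chi_1,\chi_B)$ to the internal hom. We have $s_U^*\chi_B\simeq S^{B\otimes U}\otimes\chi_B$. So the value of this map at $U$ is its value at $0$ tensored with $S^{B\otimes U-U}$, and it is an equivalence. By compactness and induction on $\dim A$,
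$$\mathrm{map}(\chi_A\otimes\chi_1,\chi_B)\simeq\operatorname{colim}_{b\in S(B)}\Sigma^\infty_+\mathcal J(A,b^\perp)\simeq\Sigma^\infty_+\mathcal J(A\oplus\mathbb R,B).\qquad∎$$

We now recall the constructions of [MT]. Let $\mathcal M=\mathrm{RMod}_{\mathrm{OEpi}}$ be $\mathrm{Fun}(\mathcal J,\mathrm{Sp})$ with Day convolution. Restriction $\mathcal M\to\mathrm{OSeq}$ is conservative and preserves colimits. It has a symmetric monoidal left adjoint. The projection formula holds, since $y_A\otimes h_B\simeq h_{A\oplus B}$ as orthogonal sequences. By [MNN, Proposition 5.29],
$$\mathcal M\simeq\mathrm{Mod}_{\mathcal A}(\mathrm{OSeq})$$
symmetric monoidally, where $\mathcal A=(\mathbb S,\mathbb S,\dots)$. The functor $\mathrm{Triv}$ is restriction along the augmentation $\mathcal A\to y_0$. Its left adjoint is the tensor functor $Q=y_0\otimes_{\mathcal A}-$.

Let $\mathcal K\subset\mathcal M$ be the full spectral subcategory on the objects $\mathrm{Triv}(y_n)$. Then $\mathcal W$ is the category of spectral functors $\mathcal K\to\mathrm{Sp}$, and Koszul duality is $K(R)=\mathrm{map}(R,-)|_{\mathcal K}$. Thus $uK=\mathbb DQ$.

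The Fourier transform of $F\in\mathcal E$ is the object $\widehat F\in\mathcal M$ given by $\widehat F(A)=\mathrm{map}(F,\chi_A)$. The functor $\Theta:\mathcal E\to\mathcal W$ is the colimit-preserving functor given on compact objects by $K(\widehat F)$.

### Proof of Theorem A

*The tensor product.* The subcategory $\mathcal M^f$ of levelwise finite modules is closed under $\otimes_{\mathcal A}$, and $Q$ preserves levelwise finiteness. Indeed, the normalized bar constructions are finite in each weight.

Restriction
$$r:\mathrm{Ind}\big((\mathcal M^f)^{op}\big)=\mathrm{Fun}^{\rm ex}(\mathcal M^f,\mathrm{Sp})\to\mathcal W$$
has a fully faithful right adjoint, namely enriched right Kan extension. The composite $ur$ is the Ind-extension of $\mathbb DQ$, so it is a tensor functor by Lemma 3.1. Since $u$ is conservative, $\ker r=\ker ur$ is a tensor ideal. The tensor product therefore descends to $\mathcal W$, making $r$, $u$ and $K|_{\mathcal M^f}$ symmetric monoidal.

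*The underlying sequence.* If $T_nF=0$, then $\widehat F$ vanishes in weights $\le n$, and hence so does $K(\widehat F)$. The generators of $\ker T_n$ in (O2) are compact. Therefore $\Theta$ sends $T_n$-equivalences to equivalences in weights $\leq n$.

By Lemma 3.2, $\widehat{\chi_A}=h_A$. So $u\Theta\chi_n$ is the regular bimodule $\mathbb S[O(n)]$ in weight $n$. By (O3), the weight $n$ part of $u\Theta F$ is therefore $\Theta_nF$, in agreement with [MT].

*Monoidality of $\Theta$.* The functor $A\mapsto\chi_A$ is symmetric monoidal, so the Fourier transform is lax symmetric monoidal. It takes compact objects into $\mathcal M^f$. Hence $\Theta$ is oplax symmetric monoidal on compact objects. Its structure map extends by colimits to a map
$$\Theta(F\otimes F')\to\Theta F\otimes\Theta F'$$
for all $F,F'\in\mathcal E$.

By Lemma 3.2(b), the symmetric monoidal Yoneda embedding $A\mapsto h_A$ agrees with $A\mapsto\widehat{\chi_A}$. So the unit is preserved, and the structure map is an equivalence on pairs $(\chi_A,\chi_B)$. By (O3) it is an equivalence on all pairs of polynomial functors. In weights $\le n$, neither side changes when $F,F'$ are replaced by $T_nF,T_nF'$, because $\ker T_n$ is an ideal. So the map is always an equivalence. Thus $\Theta$ is symmetric monoidal on compact objects, and hence on $\mathcal E$.

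*The counterexample.* The underlying sequence of $\mathrm{Triv}(y_1)\otimes_{\mathcal A}\mathrm{Triv}(y_1)$ is $y_2\otimes(y_0\otimes_{\mathcal A}y_0)$. Since $(y_0\otimes_{\mathcal A}y_0)_1\simeq\Sigma\mathbb S$, it is nonzero in weight $3$. But $\mathrm{Triv}(y_1\otimes y_1)$ is concentrated in weight $2$. ∎

## 4. Algebras as tensor functors

Let $\mathcal V$ be $\mathcal W$ or $\mathrm{OSeq}$. Limits and colimits in $\mathcal V$ are computed weightwise. Let $\mathcal V_{>n}$ be the ideal of objects that vanish in weights $\le n$. The quotient $\mathcal V/\mathcal V_{>n}$ is given by restriction to those weights, so
$$\mathcal V\simeq\lim_n\mathcal V/\mathcal V_{>n}.$$

**Lemma 4.1.** *For $Z\in\mathcal V$ and $Y\in\mathcal V_{>0}$, the norm $(Z\otimes Y^{\otimes k})_{h\Sigma_k}\to(Z\otimes Y^{\otimes k})^{h\Sigma_k}$ is an equivalence.*

*Proof.* The weight $n$ part of $Z\otimes Y^{\otimes k}$ is the colimit of a $\Sigma_k$-equivariant local system. Its base is the space of orthogonal decompositions $\mathbb R^n=A_0\oplus\dots\oplus A_k$ with $A_1,\dots,A_k\neq0$. This is a closed manifold on which $\Sigma_k$ acts freely. An equivariant cell structure exhibits the colimit as a finite extension of induced $\Sigma_k$-spectra. ∎

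Call $\Phi\in\mathrm{Tens}(\mathcal F_{\mathcal C},\mathcal V)$ *convergent* if, for all $n\geq0$, the condition $P_nH=0$ implies $\Phi(H)\in\mathcal V_{>n}$. Here $P_n$ is the $n$-excisive approximation. Let $\mathrm{Conv}(\mathcal C)$ be the full subcategory of convergent tensor functors. The bar construction shows that $\Phi_X$ is convergent when $X\in\mathcal V_{>0}$.

**Theorem 4.2.** *For $\mathcal C\in\{\mathcal S_*,\mathrm{Sp}\}$, the functor $X\mapsto\Phi_X$ is an equivalence*
$$\mathrm{Alg}_{\mathcal O_{\mathcal C}}(\mathcal V_{>0})\simeq\mathrm{Conv}(\mathcal C).$$
*Evaluation at $\Sigma^\infty$, which is a coalgebra by the diagonal, is an equivalence $\mathrm{Conv}(\mathcal S_*)\simeq\mathrm{coAlg}(\mathcal V_{>0})$.*

The *Chevalley–Eilenberg coalgebra* of $X$ is $\mathrm{CE}(X)=\Phi_X(\Sigma^\infty)$. Its underlying object is $\cot X=\mathbf 1\circ_{\mathbb L}X$, and $\cot$ is left adjoint to the trivial algebra functor $\mathrm{triv}$. Steps 2 and 3 below adapt the pronilpotent Koszul duality argument of Francis and Gaitsgory [FG]; see also [H].

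*Proof.* **Step 1: evaluation at $\Sigma^\infty$ is fully faithful.**

Let $\mathrm{Surj}$ be the category of finite sets and surjections. With Day convolution, $\mathcal F'=\mathrm{Fun}(\mathrm{Surj},\mathrm{Sp})$ is the free stable presentably symmetric monoidal category on a coalgebra. So $\Sigma^\infty$ is classified by a tensor functor $\mathcal F'\to\mathcal F_{\mathcal S_*}$. It sends the representable generators to the powers $(\Sigma^\infty)^{\otimes k}$.

The $k$th power is the total cofibre of the cube of corepresentables $X\mapsto\Sigma^\infty_+X^S$, for $S\subset\{1,\dots,k\}$. So it is compact, and Yoneda gives
$$\mathrm{map}\big((\Sigma^\infty)^{\otimes k},(\Sigma^\infty)^{\otimes l}\big)\simeq\Sigma^\infty_+\mathrm{Surj}(l,k).$$
Thus $\mathcal F'$ embeds as the localizing subcategory generated by the powers. This subcategory contains all finitary homogeneous functors. Hence it contains the category $\mathrm{Exc}_n$ of finitary $n$-excisive functors.

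By (G2), $\ker P_n$ is an ideal. So $P_n$ exhibits $\mathrm{Exc}_n$ as a symmetric monoidal localization of both $\mathcal F_{\mathcal S_*}$ and $\mathcal F'$. Modulo $\mathcal V_{>n}$, convergent functors factor through $\mathrm{Exc}_n$. The mapping spaces between them are therefore unchanged by restriction to $\mathcal F'$. Now take the limit over $n$.

**Step 2: for $Y\in\mathcal V_{>0}$, the counit $\cot\mathrm{triv}\,Y\to Y$ exhibits $\mathrm{CE}(\mathrm{triv}\,Y)$ as the cofree coalgebra on $Y$.**

We use the criterion for free algebras [HA, 3.1.1.16, 3.1.3.2] in $\mathcal V^{op}$. It suffices to show that, for every $Z\in\mathcal V$, the iterated comultiplications and the counit give an equivalence
$$Z\otimes\mathrm{CE}(\mathrm{triv}\,Y)\to\prod_{k\ge1}(Z\otimes Y^{\otimes k})^{h\Sigma_k}.\tag{4.1}$$

We have $\mathrm{triv}\,Y=\partial_*\Omega^\infty\circ Y$. So (2.1) identifies the coalgebra $\mathrm{CE}(\mathrm{triv}\,Y)$ with $\partial_*(\Sigma^\infty\Omega^\infty)\circ Y$. The counit is projection onto arity one.

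The $k$th cross-effect of $\Sigma^\infty\Omega^\infty$ is $\bigotimes_i\Sigma^\infty\Omega^\infty E_i$. On this summand, the composite
$$\Sigma^\infty\Omega^\infty\Big(\bigoplus_iE_i\Big)\to\Big(\bigoplus_iE_i\Big)^{\otimes k}\to E_1\otimes\dots\otimes E_k$$
is the tensor product of the counits, which is a multilinearization. Hence
$$\partial_*(\Sigma^\infty\Omega^\infty)\to\prod_{k\geq1}(\mathbf 1^{\circledast k})^{h\Sigma_k}$$
is an equivalence of symmetric sequences.

Apply $Z\otimes(-\circ Y)$. This functor preserves homotopy orbits and is compatible with norms. The norm is invertible for $\mathbf 1^{\circledast k}$, and by Lemma 4.1 also for its image. So the functor preserves these homotopy fixed points. It preserves the product too, since the product is finite in each arity and in each weight. This proves (4.1).

**Step 3: $\mathrm{CE}$ is an equivalence.**

By Step 2, it suffices to show that $\cot$ and the forgetful functor on $\mathrm{coAlg}(\mathcal V_{>0})$ are both comonadic. We use the dual of [HA, 4.7.3.5].

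The forgetful functor is conservative, and it has a right adjoint by Step 2. It creates totalizations that split in $\mathcal V$. To see this, apply [HA, 3.2.3.2] to presheaves on $\mathcal V^{op}$ and note that the Yoneda embedding preserves split realizations.

For $\cot$, filter a right $\mathbb L$-module $N$ by arity. This gives a natural decreasing filtration of $N\circ_{\mathbb L}X$. Its $k$th stage lies in weights $\geq k$, and its quotients are
$$\big(N(k)\otimes(\cot X)^{\otimes k}\big)_{h\Sigma_k}.\tag{4.2}$$
Take $N=\mathbb L$. We find that if $\cot f$ is an equivalence in weights $\le n$, then so is $f$. In particular, $\cot$ is conservative.

Now let $X^\bullet$ be a cosimplicial algebra such that $\cot X^\bullet$ is split, with limit $Z$. The quotients (4.2) are then split, with limits $(N(k)\otimes Z^{\otimes k})_{h\Sigma_k}$. Only finitely many of them matter in each weight. This has two consequences.

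- The functor $N\mapsto\mathrm{Tot}(N\circ_{\mathbb L}X^\bullet)$ preserves colimits.
- The map $(\mathrm{Tot}X^\bullet)^{\otimes k}\to\mathrm{Tot}((X^\bullet)^{\otimes k})$ is an equivalence. Indeed, the comparison map for $k$ separate cosimplicial objects is exact in each and invertible when all are split. Modulo any $\mathcal V_{>n}$, the object $X^\bullet$ is a finite extension of split objects.

So $N\circ_{\mathbb L}\mathrm{Tot}X^\bullet\to\mathrm{Tot}(N\circ_{\mathbb L}X^\bullet)$ is a map of colimit-preserving functors of $N$. It is invertible on the generators $\mathbb L^{\circledast k}$, and hence for $N=\mathbf 1$. Thus $\cot$ preserves this totalization.

Steps 1 and 3 together prove both assertions for $\mathcal S_*$.

**Step 4: spectra.**

The category $\mathrm{Sp}^{\rm fin}$ is the sequential colimit of $\mathcal S_*^{\rm fin}$ along $\Sigma$. Left Kan extension along $\Sigma$ is $H\mapsto H\Omega$, as one checks on corepresentables. So $\mathcal F_{\mathrm{Sp}}$ is the colimit of copies of $\mathcal F_{\mathcal S_*}$ along these tensor functors, with structure maps $H\mapsto H\Omega^\infty\Sigma^k$. These maps preserve $\ker P_n$ by (G1). We obtain a fully faithful functor
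$$\mathrm{Conv}(\mathrm{Sp})\hookrightarrow\lim_k\mathrm{Conv}(\mathcal S_*)\simeq\lim_k\mathrm{Alg}_{\mathbb L}(\mathcal V_{>0}).$$

By (2.1) and the exactness in (G1), the transition functor is $X\mapsto\partial_*\Omega\circ_{\mathbb L}X\simeq\Omega X$. So the limit is the stabilization of $\mathrm{Alg}_{\mathbb L}(\mathcal V_{>0})$. Taking the underlying object of the zeroth term identifies this with $\mathcal V_{>0}$ [H, Proposition 6.3].

The resulting fully faithful functor $\mathrm{Conv}(\mathrm{Sp})\to\mathcal V_{>0}$ sends $\Phi_Y$ to $\partial_*\Omega^\infty\circ Y=Y$, naturally in $Y$. It is therefore an equivalence, with inverse $Y\mapsto\Phi_Y$. ∎

## 5. The mixed chain rule

The next lemma takes the place of connectivity hypotheses.

**Lemma 5.1.** *Let $B:\mathcal J\to\mathcal S_*$ be reduced, and let $B^\circ(V)$ be the basepoint component of $B(V)$. Then $B^\circ\to B$ and all its base changes are $T_n$-equivalences, for every $n$.*

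*Proof.* By left exactness, $P'=T_nB^\circ\to P=T_nB$ is objectwise an inclusion of components. Suppose that $x\in P(V)$ maps into $P'(V\oplus\mathbb R)$. Then it maps into $P'(V\oplus U)$ for every $U\neq0$, so $x\in P'(V)$ by (O1).

Since $P$ is reduced, every $x$ maps to the basepoint component of some $P(V\oplus\mathbb R^k)$. Descending induction on $k$ gives $P'=P$. The statement about base changes follows from left exactness. ∎

The Čech nerve of $*\to B$ has terms $(\Omega B)^p$ and realization $B^\circ$. So for a pointed map $X\to B$ with fibre $Y$ we have, naturally,
$$X\times_BB^\circ\simeq\big|(\Omega B)^\bullet\times Y\big|.\tag{5.1}$$

**Proposition 5.2.** *For reduced $F:\mathcal J\to\mathcal C$, the tensor functor $H\mapsto\Theta(HF)$ is convergent.*

*Proof.* A finitary functor is $n$-excisive if it is so on finite objects [HA, 6.1.5.4]. Hence $\ker P_n$ is generated by the total cofibres of the cubes $\Sigma^\infty_+\mathrm{Map}(K_\bullet,-)$, where $K_\bullet$ is a strongly cocartesian $(n+1)$-cube in $\mathcal C^{\rm fin}$.

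The functors $B_S=\mathrm{Map}(K_S,F)$, for $S\subset\{0,\dots,n\}$, are reduced and form a strongly cartesian cube. Put $B=B_\emptyset$ and $Y_i=\mathrm{fib}(B_{\{i\}}\to B)$. By Lemma 5.1, pulling the cube back to $B^\circ$ does not change its image under $\Theta\Sigma^\infty_+$.

By (5.1), the pulled-back cube is the realization of the cubes $S\mapsto(\Omega B)^p\times\prod_{i\in S}Y_i$. After applying $\Sigma^\infty_+$, their total cofibres are
$$\Sigma^\infty_+(\Omega B)^p\otimes\bigotimes_{i=0}^n\Sigma\Sigma^\infty Y_i.$$
Each $Y_i$ is reduced, so $\Theta\Sigma^\infty Y_i\in\mathcal V_{>0}$. By Theorem A, $\Theta$ takes these total cofibres into $\mathcal V_{>n}$. ∎

### Proof of Theorem B

By Proposition 5.2 and Theorem 4.2, there is a unique algebra $\mathfrak L(F)\in\mathrm{Alg}_{\mathcal O_{\mathcal C}}(\mathcal V_{>0})$, functorial in $F$, with an equivalence of tensor functors
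$$\Theta(-\circ F)\simeq\Phi_{\mathfrak L(F)}.$$
For $\mathcal C=\mathrm{Sp}$, evaluation at the identity gives $\mathfrak L(F)\simeq\Theta F$. For $\mathcal C=\mathcal S_*$, evaluation at $\Sigma^\infty$ gives $\mathrm{CE}\,\mathfrak L(F)\simeq\Theta\Sigma^\infty F$. By Theorem 4.2, this characterizes $\mathfrak L(F)$.

By (2.1),
$$\Phi_{\mathfrak L(GF)}\simeq\Theta(-\circ GF)\simeq\Phi_{\mathfrak L(F)}(-\circ G)\simeq\Phi_{\partial_*G\circ_{\mathcal O_{\mathcal C}}\mathfrak L(F)}.$$
Theorem 4.2 now gives part (2).

It remains to identify the underlying sequence of $\mathfrak L(F)$ for space-valued $F$. We need three properties of $\mathfrak L$.

*(i) It takes $T_n$-equivalences to equivalences in weights $\leq n$.* This holds for $\cot\mathfrak L=\Theta\Sigma^\infty$, and so for $\mathfrak L$ by (4.2).

*(ii) We have $\mathfrak L(\Omega^\infty E)\simeq\mathrm{triv}\,\Theta E$ for reduced $E\in\mathcal E$.* This is part (2) for $G=\Omega^\infty$.

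*(iii) It takes a fibre sequence $Y\to X\to B$ of reduced functors to a fibre sequence in $\mathcal V$.* Colimits of coalgebras are computed in $\mathcal V$. The product of coalgebras $C$ and $C'$ is $C\oplus C'\oplus(C\otimes C')$. So $\Theta\Sigma^\infty$, viewed as a functor to coalgebras, preserves colimits and finite products. Hence the underlying object of $\mathfrak L$ preserves realizations and finite products. Apply it to the simplicial sequence
$$Y\to(\Omega B)^\bullet\times Y\to(\Omega B)^\bullet .$$
The result is a split fibre sequence in each degree. Now realize, and use (5.1), Lemma 5.1 and (i).

By (ii) and (O3), $\mathfrak L(D_kF)$ is $\Theta_kF$, concentrated in weight $k$. By (i) and (iii), the natural maps
$$\mathfrak L(F)_n\to\mathfrak L(T_nF)_n\leftarrow\mathfrak L(D_nF)_n\simeq\Theta_nF$$
are equivalences. ∎

## 6. Embedding spaces

From now on $\mathcal V=\mathrm{OSeq}$. We lift Kontsevich's graph model of configuration spaces [Ko] to orthogonal sequences. The cancellation in Lemma 6.2 follows its algebraic counterpart in [LV]. Our prime graphs correspond to the internally connected graphs of [SW].

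### 6.1. Moduli of graphs

A *graph* $\Gamma$ is a finite connected graph with a base vertex $*$, in which every other vertex has valence at least $3$. Loops and multiple edges are allowed. The *legs* of $\Gamma$ are the half-edges at $*$, and they form a set $L(\Gamma)$. Call $\Gamma$ *prime* if $\Gamma\setminus *$ is nonempty and connected. Every graph is uniquely a wedge of prime graphs.

Put $H_\Gamma=H_1(\Gamma;\mathbb R)$. There are finitely many graphs with $\dim H_\Gamma=n$, and each has at most $2n$ legs.

Let $C_\Gamma$ be the space of length functions $\ell:E(\Gamma)\to[0,\infty)$ whose zero set is a forest. For such $\ell$, the form $q_\ell(z)=\sum_e\ell_ez_e^2$ on $H_\Gamma$ is positive definite. Let $P_\Gamma(A)$ be the space of pairs $(\ell,\varphi)$, where $\ell\in C_\Gamma$ and $\varphi:A\to(H_\Gamma,q_\ell)$ is an isometric isomorphism. For a space $X$, define
$$\mathcal G(X)(A)=\Big(\bigvee_\Gamma X^{L(\Gamma)}_+\wedge P_\Gamma(A)^+\Big)\Big/\!\sim .$$
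Here $(-)^+$ is one-point compactification. The relation identifies isomorphic data and collapses edges of length zero. When a collapse moves a half-edge to $*$, that half-edge inherits the label of the collapsed leg that joined it to $*$.

Wedge sum of graphs makes $\mathcal G(X)$ a commutative monoid in orthogonal sequences of pointed spaces. The non-prime graphs form a closed subspace. Let $\mathcal H(X)$ be the quotient by this subspace, and put $\mathcal H_n(X)=\mathcal H(X)(\mathbb R^n)$. **Below, $\mathcal G$ and $\mathcal H$ also denote their suspension spectra.**

Polar decomposition gives an equivariant homeomorphism $P_\Gamma(A)\cong C_\Gamma\times\mathrm{Iso}(A,H_\Gamma)$, where $\mathrm{Iso}$ denotes isometries for unit edge lengths. The space $C_\Gamma^+$ is the cube $[0,\infty]^{E(\Gamma)}$ modulo a subcomplex. Hence the number of edges filters $\mathcal G(X)$ and $\mathcal H(X)$ by cofibrations. The filtration quotients are wedges of the spaces
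$$\big(X_+^{L(\Gamma)}\wedge S^{E(\Gamma)}\wedge\mathrm{Iso}(A,H_\Gamma)_+\big)/\mathrm{Aut}(\Gamma).\tag{6.1}$$

These orbits are homotopy orbits, because $\mathrm{Aut}(\Gamma)$ acts faithfully on $H_\Gamma$. Indeed, it acts faithfully on $\pi_1(\Gamma,*)$, and the kernel of $\mathrm{Aut}(F_n)\to GL_n(\mathbb Z)$ is torsion-free by a theorem of Baumslag and Taylor. In particular, $\mathcal G$ and $\mathcal H$ are homotopy functors of $X$.

The *trivial* nonunital commutative algebra or coalgebra on $Y$ can be defined as follows. Place $Y$ in degree $1$ of an auxiliary grading, where it has a unique such structure, and then forget the grading. This description shows that $\mathbb D$ exchanges levelwise finite trivial algebras and coalgebras. Let $\mathrm{aq}$ be left adjoint to the trivial commutative algebra functor.

**Lemma 6.1.** *There is a natural equivalence $\mathrm{aq}\,\mathcal G(X)_{>0}\simeq\mathcal H(X)$.*

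*Proof.* The quotient map is a map of nonunital algebras $\mathcal G(X)_{>0}\to\mathrm{triv}\,\mathcal H(X)$. It respects the multiplicative filtration by number of edges, which is finite in each weight. By (6.1) and unique prime decomposition, $\mathrm{gr}\,\mathcal G(X)_{>0}$ is the free nonunital commutative algebra on its summand $\mathrm{gr}\,\mathcal H(X)$. Since $\mathrm{aq}$ commutes with $\mathrm{gr}$, the adjoint map is an equivalence. ∎

Take $X=\underline k=\{1,\dots,k\}$. For $i<j$, let $e_{ij}\simeq\Sigma y_1$ be the subobject of $\mathcal G(\underline k)$ given by a single edge with legs labelled $i$ and $j$. Call a set $S$ of pairs $i<j$ *admissible* if their larger entries are distinct.

**Lemma 6.2.** *Multiplication gives an equivalence*
$$\bigoplus_{S\text{ admissible}}\ \bigotimes_{(i,j)\in S}e_{ij}\simeq\mathcal G(\underline k).$$

*Proof.* Divide the labelled graphs into four types.

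0. No leg is labelled $k$.
1. Exactly one leg is labelled $k$, and its edge is a loop at $*$.
2. Exactly one leg is labelled $k$, and its edge ends at a vertex other than $*$.
3. At least two legs are labelled $k$.

Types 0 and 1 form the closed subobject $\mathcal G(\underline{k-1})\otimes(y_0\oplus\bigoplus_{i<k}e_{ik})$. By induction, it suffices to show that the quotient by this subobject is contractible.

Collapsing the distinguished edge is a bijection from type 2 to type 3, and it preserves automorphism groups. Its inverse moves all legs labelled $k$ to a new vertex, joined to $*$ by a new leg labelled $k$.

Filter the quotient by the number of edges other than the distinguished one. Each matched pair contributes one wedge summand to a filtration quotient. This summand has the contractible smash factor $[0,\infty)^+$, which records the length of the distinguished edge. ∎

### 6.2. A dual form of Theorem B

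Let $\mathrm{Inj}(A,V)$ be the space of injective linear maps, and put
$$\mathcal I(V)(A)=\Sigma^\infty\mathrm{Inj}(A,V)^+.$$
The collapse maps $\mathrm{Inj}(A,V)^+\wedge\mathrm{Inj}(B,V)^+\to\mathrm{Inj}(A\oplus B,V)^+$ make $\mathcal I(V)$ a commutative algebra in $\mathrm{OSeq}$. For $E\in\mathcal E$, let $\mathrm{map}(E,\mathcal I)\in\mathrm{OSeq}$ be the sequence of spectra of transformations natural in $V$.

**Lemma 6.3.** *(a) On compact $E$, the functor $\mathrm{map}(E,\mathcal I)$ is symmetric monoidal, and $\Theta E\simeq\mathbb D\,\mathrm{map}(E,\mathcal I)$ as symmetric monoidal functors.*

*(b) If $F:\mathcal J\to\mathcal S_*$ is reduced and $\Sigma^\infty F$ is compact, then naturally*
$$\Theta F\simeq\mathbb D\,\mathrm{aq}\,\mathrm{map}(\Sigma^\infty F,\mathcal I).$$

*Proof.* (a) The collapses $\mathrm{Hom}(A,V)^+\to\mathrm{Inj}(A,V)^+$ define a map of commutative algebras $\chi_\bullet(V)\to\mathrm{Triv}\,\mathcal I(V)$. It induces a monoidal transformation $Q\widehat E\to\mathrm{map}(E,\mathcal I)$. It suffices to show that this is an equivalence for $E=h_V$.

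Filter $\mathrm{Hom}(A,V)^+$ by rank. The $r$th quotient is $\mathcal J(\mathbb R^r,A)_+\wedge_{O(r)}\mathrm{Inj}(\mathbb R^r,V)^+$. As a functor of $A$, this is the free $\mathcal A$-module on $\mathcal I(V)_r$. Hence $Q\chi_\bullet(V)\simeq\mathcal I(V)$.

(b) Put $R=\mathrm{map}(\Sigma^\infty F,\mathcal I)$. The coalgebra $\mathrm{CE}(\mathbb L\circ Y)=\mathbf 1\circ Y$ is trivial, as the arity grading shows. For levelwise finite $Y$ of positive weight, Theorems B and 4.2 give
$$\mathrm{Map}(Y,\Theta F)\simeq\mathrm{Map}_{\rm coAlg}(\mathrm{triv}\,Y,\mathbb DR)\simeq\mathrm{Map}_{\rm CAlg}(R,\mathrm{triv}\,\mathbb DY)\simeq\mathrm{Map}(Y,\mathbb D\,\mathrm{aq}\,R).$$
These $Y$ include all compact objects of $\mathrm{OSeq}_{>0}$, so the claim follows. ∎

### 6.3. Unions of balls

Let $\sigma$ be the symmetric monoidal autoequivalence of $\mathrm{OSeq}$ given by $(\sigma X)(A)=S^{A\otimes\mathbb R^d}\otimes X(A)$.

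Let $U\subset\mathbb R^d$ be a disjoint union of open round balls $U_1,\dots,U_k$. Following [ALV], let $F_U(V)$ be the space of embeddings $U\to\mathbb R^d\oplus V$ that are translations on each ball. It is based at the inclusion. Evaluation at the centres is an equivalence to the configuration space of $k$ points in $\mathbb R^d\oplus V$, by dilation. In particular, $F_U$ is reduced.

Straight-line paths to the inclusion consist of immersions. They define an equivalence
$$F_U(V)\simeq\overline{\mathrm{Emb}}(U,\mathbb R^d\oplus V),$$
natural in $V$ and in inclusions of such sets $U$.

**Proposition 6.4.** *There is an equivalence of commutative algebras $\mathcal G(U)\simeq\sigma\,\mathrm{map}(\Sigma^\infty_+F_U,\mathcal I)$, natural in $U$. Consequently $\Theta F_U\simeq\sigma\mathbb D\mathcal H(U)$, naturally in $U$.*

*Proof.* The second claim follows from the first by Lemmas 6.1 and 6.3. The compactness needed there is established in (6.3) below.

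*The map.* Let $f\in F_U(V)$, and let $(\Gamma,x,\ell,\varphi)$ be a point of $\mathcal G(U)(A)$, with labels $x\in U^{L(\Gamma)}$. For a cycle $z$, let $z_\lambda$ be its flow into $*$ along the leg $\lambda$. Define
$$\delta:H_\Gamma\to\mathbb R^d\oplus V,\qquad\delta(z)=\sum_{\lambda\in L(\Gamma)}z_\lambda f(x_\lambda).$$
By conservation of flow, $\delta$ is unchanged when edges are collapsed. Define
$$F_U(V)_+\wedge\mathcal G(U)(A)\to\big(\mathrm{Hom}(A,\mathbb R^d)\times\mathrm{Inj}(A,V)\big)^+\tag{6.2}$$
to be $\delta\varphi$ if its $V$-component is injective, and the basepoint otherwise.

*Continuity at infinity.* Fix $\Gamma$ and a component of $U^{L(\Gamma)}$. Form $\Gamma'$ by splitting $*$ into one vertex for each ball, attaching the legs according to their labels.

Suppose that $\Gamma'$ contains a cycle. Its net flow into each ball is zero. The $V$-component of $f$ is constant on each ball, so the $V$-component of $\delta$ kills this cycle. Then (6.2) is constant at the basepoint.

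Suppose instead that $\Gamma'$ is a forest. Every simple cycle $z$ of $\Gamma$ is then a path in $\Gamma'$ between two different balls. Since $f$ is injective, $\delta z\ne0$. By the valence condition, every edge lies on such a cycle. If $\delta\varphi$ stays in a compact subset of $\mathrm{Hom}(A,\mathbb R^d)\times\mathrm{Inj}(A,V)$, then for some constant $c>0$,
$$c^{-1}q_\ell(z)\le|\delta z|^2\le c\,q_\ell(z).$$
So the lengths of all simple cycles are bounded above and away from zero, locally uniformly in $(f,x)$. This confines $\ell$ to a compact subset of $C_\Gamma$, which proves continuity.

The maps (6.2) are $O(A)$-equivariant, unital and multiplicative, and they are natural in $V$ and $U$. Their adjoint is the required map of algebras.

*Reduction to two balls.* Put $F_{ij}=F_{U_i\sqcup U_j}$. Then $F_{ij}(V)\simeq S(\mathbb R^d\oplus V)$, so $\Sigma^\infty F_{ij}\simeq\Sigma^{d-1}\chi_1$. The diagonal and the restriction maps give
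$$\Sigma^\infty_+F_U\to\bigoplus_{S\text{ admissible}}\ \bigotimes_{(i,j)\in S}\Sigma^\infty F_{ij}.\tag{6.3}$$
This is an equivalence, because the admissible products of the Gauss classes form a basis of the integral cohomology of configuration space [C]. In particular, $\Sigma^\infty_+F_U$ is compact.

By Lemma 6.3(a), $\sigma\,\mathrm{map}(\Sigma^\infty_+F_U,\mathcal I)$ is the sum of the admissible products of the objects $c_{ij}=\sigma\,\mathrm{map}(\Sigma^\infty F_{ij},\mathcal I)$. Apply Lemma 6.2 to the set of centres. It remains to show that $e_{ij}\to c_{ij}$ is an equivalence.

*Two balls.* Write $s=s_d$, and let $\mathcal I_1\in\mathcal E$ be the weight one part of $\mathcal I$. On $e_{ij}$, the pairing is
$$(w,\ell,\pm)\mapsto\pm w/\sqrt\ell,$$
where $w$ is the difference of the images of the two centres. We may restrict $w$ to the unit sphere, and so replace $\Sigma^\infty_+F_{ij}$ by $s^*h_1$.

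With $d=0$, the same formula defines an equivalence
$$\Sigma y_1\to\mathrm{map}(h_1,\mathcal I_1)=\Sigma^\infty(\mathbb R\setminus0)^+.$$
Our map is the composite of this equivalence with the case $E=h_1$ of
$$\mathrm{map}(E,\mathcal I_1)\to\mathrm{map}(s^*E,s^*\mathcal I_1)\to\mathrm{map}(s^*E,\sigma\mathcal I_1).\tag{6.4}$$
The second arrow is induced by the collapse $((\mathbb R^d\oplus V)\setminus0)^+\to(\mathbb R^d\times(V\setminus0))^+$.

For $E=\chi_0$, both ends of (6.4) vanish. For $E=\chi_1$, the source is the free $\mathbb S[O(1)]$-module on the collapse $\kappa:\chi_1\to\mathcal I_1$, by Lemma 3.2(b) and the proof of Lemma 6.3(a). The image of $\kappa$ is $S^d\wedge\kappa$, which freely generates the target. Since $h_1=\mathrm{fib}(\chi_0\to\chi_1)$, the map (6.4) is an equivalence for $E=h_1$. ∎

### 6.4. Proof of Theorem C

For open $O\subset\mathbb R^d$, put $\mathbf E(O)=\overline{\mathrm{Emb}}(O,\mathbb R^d\oplus-)$. Let $\mathcal B(O)$ be the poset of finite disjoint unions of open round balls in $O$.

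For every finite set $L$ we have $\operatorname{colim}_{U\in\mathcal B(O)}U^L\simeq O^L$. This follows from [HA, A.3.1], since the $U$ containing a given finite subset form a cofiltered poset. By (6.1), we get $\operatorname{colim}_U\mathcal H(U)\simeq\mathcal H(O)$. Proposition 6.4 therefore gives a natural map
$$\Theta_n\mathbf E(O)\to\lim_{U\in\mathcal B(O)^{op}}\Theta_n\mathbf E(U)\simeq(\sigma\mathbb D\mathcal H(O))_n.\tag{6.5}$$
We claim that (6.5) is an equivalence when $O$ is the interior of a compact codimension zero submanifold. Both sides are isotopy invariant, so the claim holds for finite disjoint unions of discs.

Put $k=2n$. We show that, on such open sets, both sides are polynomial of degree $\le k$ in the sense of manifold calculus [W2]. This means that removing $k+1$ disjoint closed subsets gives a cartesian cube.

For the right side, this follows from (6.1). Since $|L(\Gamma)|\leq k$, the $L(\Gamma)$th powers of the $k+1$ complements form an open cover of $O^{L(\Gamma)}$.

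For the left side, we use the convergence theorem of Goodwillie, Klein and Weiss [GK, GW]. For $\dim V\ge3$, it says that the map from $\mathbf E(O)(V)$ to its $k$th manifold calculus approximation is $(k(\dim V-2)+1-d)$-connected. Since $k\geq n+1$, this map is a $T_n$-equivalence by (O4). The approximation is polynomial of degree $\leq k$, and $\Theta_n$ preserves finite limits.

Now induct over a handle decomposition of $O$. Remove $k+1$ disjoint thickened parallel cocores from a handle of maximal index $q>0$. Every vertex of the resulting cube other than $O$ has fewer $q$-handles and no handles of higher index. So (6.5) is an equivalence at those vertices, and hence at $O$. This proves the claim.

Finally, let $O$ be a tubular neighbourhood of $M$. Restriction $\mathbf E(O)(V)\to\overline{\mathrm{Emb}}(M,\mathbb R^d\oplus V)$ is an equivalence for $V\ne0$, so it induces an equivalence on derivatives. Also $\mathcal H(M)\simeq\mathcal H(O)$. The formula for $\mathbb D$ in Lemma 3.1 turns (6.5) into Theorem C. ∎

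**Example.** For $n=1$ there are two prime graphs: a loop at $*$, and a loop joined to $*$ by an edge. They give
$$\mathcal H_1(M)\simeq\Sigma(M\times M/\Delta),$$
with $O(1)$ exchanging the factors. Theorem C then recovers the deleted square familiar from Haefliger's metastable theory.
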